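# The Simplex Method on a Shifted Random Matrix with Discrete Noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be an $m\times d$ integer matrix, and let $R$ have independent integer entries, none of which takes any value with probability above $p\le 1/2$. Assume that $m$ and all entries are polynomially bounded in $d$. We prove that the shadow vertex simplex method with a random starting objective solves $\max\{\langle c,x\rangle:(M+R)x\le b\}$ in $d^{O(1+\log(m/d)/\log(1/p))}$ pivot steps with high probability, and that the order of this exponent is optimal. Thus this method has polynomial smoothed complexity exactly when each entry receives $\Omega(\log(m/d))$ random bits. For random signs, the expected number of steps is polynomial when $m=O(d)$, while the worst shift requires $d^{\Theta(\log d)}$ steps when $m=d^2$.

## 1. Introduction

### 1.1. Smallest Singular Value of Shifted Random Matrices

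Let $M$ be a deterministic $n\times n$ matrix and let $R$ have i.i.d. entries of mean zero and variance one. For Gaussian $R$, Sankar, Spielman and Teng [18] proved that
$$\mathbb P(s_{\min}(M+R)\le\varepsilon)\le C\varepsilon\sqrt n$$
for every $M$. Rudelson and Vershynin [17] obtained this estimate, up to an exponentially small term, for subgaussian $R$ and $\|M\|=O(\sqrt n)$.

Computers work with discrete data, so noise with atoms is of particular interest. Tao and Vu [20] proved a polynomial lower bound on $s_{\min}(M+R)$ for polynomially bounded integer shifts and discrete noise, and treated general shifts in [22]. Dong [11] showed that for subgaussian noise and $\|M\|\le n^\gamma$, $1/2<\gamma<1$,
$$\mathbb P(s_{\min}(M+R)\le\varepsilon n^{-\gamma})\le C\big(n^{\gamma-1/2}\varepsilon+\exp(-n^{2-2\gamma}/C)\big).$$
Further results appear in [14]; see also [12] for unshifted sign matrices and [7] for perturbations that use less randomness.

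A main motivation for these estimates is the smoothed analysis of the simplex method. However, they concern one square matrix chosen in advance, whereas the simplex method chooses its square submatrices adaptively among exponentially many. In this paper we analyze the simplex method itself under discrete noise.

### 1.2. Smoothed Analysis of the Simplex Method

Consider the linear program
$$\max\{\langle c,x\rangle: x\in\mathbb R^d,\ Ax\le b\},\tag{1.1}$$
where $A$ has rows $a_1,\dots,a_m$.

**Theorem 1.1** (Spielman and Teng [19]). *Suppose that $(A,b)$ is obtained from a matrix with rows of norm at most one by adding independent $N(0,\sigma^2)$ variables to its entries. Then a two-phase shadow vertex simplex method solves (1.1) in an expected number of pivot steps polynomial in $m$, $d$ and $1/\sigma$.*

The polynomial was improved in [23, 10, 13]. Bach and Huiberts [4] obtained $O(\sigma^{-1/2}d^{11/4}(\log m)^{7/4})$ by starting from a random objective. All these proofs use a density of the noise. The analyses in [15, 3] also use a density, since their algorithms perturb the right-hand side continuously.

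Two other kinds of result do not require a density. The sign-invariant model of [1] reverses inequalities at random, which is not a small perturbation. The bounds of [9] are polynomial in the largest subdeterminant of an integer matrix, which is typically exponentially large in our setting. We know of no earlier polynomial or quasi-polynomial smoothed bound for noise with a bounded number of random bits per entry.

### 1.3. Main Result

An *$(N,p)$-matrix* is a random matrix with independent integer entries such that
$$|A_{ij}|\le N,\qquad \max_u\mathbb P(A_{ij}=u)\le p\le 1/2.$$
The entries need not be identically distributed. For example, store arbitrary data from $[-1,1]$ with precision $\sigma$ and randomize the last bit of each entry. After scaling, this gives $N=O(1/\sigma)$ and $p=1/2$.

A *basis* is a set $B$ of $d$ rows such that $A_B$ is invertible. It is *feasible* if $x_B=A_B^{-1}b_B$ satisfies $Ax_B\le b$. Degeneracy is resolved by the lexicographic rule (see Section 2). Let $Z\in\mathbb R^d$ be a standard Gaussian vector independent of $A$. The *shadow path* is
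$$\Pi=\{B\text{ feasible}: Z+tc\in\operatorname{cone}(a_i:i\in B)\text{ for some }t\ge0\}.$$
These are the bases visited as the objective moves from $Z$ to $c$. Section 7 describes a simplex algorithm, built from such paths, that solves (1.1) or reports that it is infeasible or unbounded.

**Theorem 1.2** (Smoothed complexity with discrete noise). *Let $m\ge d\ge2$, let $A$ be an $m\times d$ $(N,p)$-matrix, and fix any $b\in\mathbb R^m$ and $c\in\mathbb R^d$. Let $T$ be either $|\Pi|$ or the total number of pivot steps of the algorithm. Put*
$$\kappa=\frac{\log m}{\log d}+\frac{\log(m/d)}{\log(1/p)}.$$
*There is an absolute constant $C$ such that the following statements hold.*

*(a) If $d\ge C$ and $\log(mN)\le d^{1/20}$, then for all $t\ge1$,*
$$\mathbb P\big(T>t\,(mN)^{C\kappa}\big)\le t^{-1}+\exp(-d^{0.9}).$$

*(b) If $\log(mN)\le d^{1/20}$ and $m\le Kd$, then $\mathbb ET\le(dN)^{C(K)}$, where $C(K)$ depends only on $K$.*

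*(c) If $p\le1/(6m)$, then $\mathbb ET\le(mN)^C$, with no restriction on $m$, $d$ or $N$.*

Independent noise in $b$ and $c$ is covered by conditioning. The dependence on $m/d$ cannot be removed, even if $b$ is perturbed as well.

**Theorem 1.3** (Matching lower bound). *Let $q\ge2$ be an integer, $d\ge C$, and $101q^6d\le m\le\exp(d^{1/20})$. Let the entries of $R\in\mathbb R^{m\times d}$ and $\xi\in\mathbb R^m$ be independent and uniform on the $q$ values $-(q-1),-(q-3),\dots,q-1$. There exist integer $M,\bar b,c$, with entries at most $d+q$ in absolute value, such that with probability at least $1-Cd^{-1/3}$ the shadow path of $(M+R,\bar b+\xi,c)$ visits at least*
$$d^{\,\log(m/d)/(C\log q)}$$
*distinct vertices.*

We now compare the two bounds. When $m$ and $N$ are polynomial in $d$ and $p=1/q$, the upper bound is $d^{O(1+\log(m/d)/\log q)}$. So the worst shift gives a polynomial path exactly when $\log(m/d)=O(\log q)$. In particular, one random bit per entry suffices when $m=O(d)$. Without noise, the path can be exponentially long even for $m\le3d$ and $N=8$ (Remark 8.2).

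We make no attempt to optimize the constants. As in [4], the starting objective is random; we do not bound shadows on a plane fixed in advance.

### 1.4. Overview of the Argument

As in [17, 11], we divide the relevant vectors into two classes. A vertex $x$ is *diffuse* if a fresh copy of any row has probability at most $1/(2m)$ of being nearly tight at $x$. Otherwise it is *structured*. "Nearly" is measured relative to the $k$th largest coordinate of $x$, where $k$ is of order $1+\log(m/d)/\log(1/p)$. The larger coordinates are located by enumeration, which accounts for the exponent.

For diffuse vertices we delete one row at a time, in the spirit of Clarkson and Shor [8], and find that a typical vertex of the path has no small nonbasic slack. Translating $Z$ shows that it typically has no small dual multiplier either. This translation argument is taken from [4]; see also [9, 15]. Between two vertices with both properties, $\langle Z,x\rangle$ changes by a definite amount.

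The main step is to show that no feasible vertex is structured. Comparing small ball probabilities at successive scales follows Tao and Vu [21, 22], and our containers are in the spirit of [21, 6]. But a union bound over bases would cost $\binom md$, which is too much. We avoid this cost by using feasibility: a row that has a chance of being nearly tight has a comparable or larger chance of being violated.

For the lower bound, we use the atoms of the noise to embed an unperturbed polytope of dimension about $\log(m/d)/\log q$.

## 2. Notation

We write $[m]=\{1,\dots,m\}$, $A_{IJ}$ for a submatrix, and
$$s_i(x)=b_i-\langle a_i,x\rangle$$
for the slack of row $i$. The $k$th largest of the numbers $|x_j|$ is $x_k^*$. The letter $C$ denotes absolute constants that may change from line to line. By Cramer's rule, an invertible $r\times r$ integer matrix $D$ with $r\le d$ and entries bounded by $N$ satisfies
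$$\|D^{-1}v\|_\infty\le(dN)^r\|v\|_\infty.\tag{2.1}$$

The lexicographic rule replaces $b_i$ by $b_i+\eta^i$. Every coordinate of $x_B$, and every slack $s_i(x_B)$ with $i\notin B$, is then a nonzero polynomial in $\eta$. There are finitely many possible $A$, so for all small $\eta>0$ these quantities are nonzero and have constant signs. In Sections 4–6, $b$ denotes this perturbed vector for one fixed small $\eta$.

Almost surely, the ray $\{Z+tc:t\ge0\}$ avoids the span of any $d-2$ rows and meets the span of any $d-1$ rows at most once. Hence consecutive bases of $\Pi$ differ by one pivot step. The path depends on $Z$ only through its direction.

## 3. Small Ball Probability

**Definition 3.1** (Lévy concentration). For a real random variable $S$, put $\mathcal L(S,\delta)=\sup_u\mathbb P(|S-u|\le\delta)$.

Adding an independent variable to $S$ does not increase $\mathcal L(S,\delta)$.

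**Definition 3.2** (Approximate vertex). A point $y$ is a *$\delta$-vertex* if $s_i(y)\ge-\delta$ for all $i$, and $|s_i(y)|\le\delta$ for at least $d$ indices $i$.

**Lemma 3.3** (Probability of an approximate vertex). *Fix $y\in\mathbb R^d$. Suppose that for each $i$ there are $L$ disjoint sets $G\subset[d]$ with $\mathcal L(\sum_{j\in G}A_{ij}y_j,\delta)\le\rho$. Let $0<\theta<1$ and $h=L\rho/\theta$. Then*
$$\mathbb P(y\text{ is a }\delta\text{-vertex})\le(1+1/h)^{-d}\exp\big(m(\theta+\rho)^L/h\big).$$

*Proof.* Fix $i$, and let $S_1,\dots,S_L$ be the partial sums in the hypothesis. Put
$$\mathcal T_i=\{|s_i(y)|\le\delta\},\qquad \mathcal V_i=\{s_i(y)<-\delta\}.$$
Call a value $u$ of $S_l$ *high* if $\mathbb P(S_l>u+2\delta)<\theta$. If $u_0$ is the least high value, then
$$\mathbb P(S_l\text{ is high})\le\mathbb P(u_0\le S_l\le u_0+2\delta)+\mathbb P(S_l>u_0+2\delta)\le\rho+\theta.$$

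Condition on the entries of row $i$ that do not occur in $S_l$. For some $v$, the events $\mathcal T_i$ and $\mathcal V_i$ become $|S_l-v|\le\delta$ and $S_l>v+\delta$. The first has conditional probability at most $\rho$. If the interval $[v-\delta,v+\delta]$ contains a value $u$ that is not high, then $v+\delta\le u+2\delta$, so the second has conditional probability at least $\theta$. Therefore
$$\mathbb P(\mathcal T_i,\ S_l\text{ is not high})\le(\rho/\theta)\,\mathbb P(\mathcal V_i).$$
Summing over $l$ and using independence gives
$$\mathbb P(\mathcal T_i)\le h\,\mathbb P(\mathcal V_i)+(\theta+\rho)^L.$$

The variables $1+h^{-1}\mathbf 1_{\mathcal T_i}-\mathbf 1_{\mathcal V_i}$ are independent and nonnegative, with expectations at most $1+(\theta+\rho)^L/h$. If $y$ is a $\delta$-vertex, their product is at least $(1+1/h)^d$. Apply Markov's inequality. $\square$

For the next two lemmas, fix a row $i$, a vector $y$ and a scale $\delta$. Let $W_j$ be the difference of two independent copies of $A_{ij}$, taken independently for different $j$. Put $\Delta(u)=\max(1-|u|,0)$.

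**Definition 3.4** (Collision function). For $G\subset[d]$, put
$$\phi_G(t)=\mathbb E\,\Delta\Big(\frac{t+\sum_{j\in G}W_jy_j}{\delta}\Big),\qquad\Phi(G)=\phi_G(0)>0.$$

Recall that $\Delta(u)=\int e^{\mathrm i\tau u}F(\tau)\,d\tau$ for an even probability density $F$, the Fejér kernel. If $\chi_G$ is the characteristic function of $\delta^{-1}\sum_{j\in G}A_{ij}y_j$, then
$$\phi_G(t)=\int\cos(\tau t/\delta)\,|\chi_G(\tau)|^2F(\tau)\,d\tau.\tag{3.1}$$

**Lemma 3.5** (Small ball probability from collisions). *If $G,G'$ are disjoint and $\Phi(G),\Phi(G')\le\rho$, then $\mathcal L(\sum_{j\in G\cup G'}A_{ij}y_j,\delta/2)\le2\rho$.*

*Proof.* Let $S$ be the sum. By (3.1) and the Cauchy–Schwarz inequality,
$$\mathbb E\,\Delta((S-u)/\delta)\le\int|\chi_G||\chi_{G'}|F\le\rho$$
for all $u$. Finally, $\Delta\ge1/2$ on $[-1/2,1/2]$. $\square$

**Lemma 3.6** (Container for one coordinate). *Let $n\ge1$ be an integer and $j\notin G$. There is a family of fewer than $1+4/(n\Phi(G))$ intervals of length $2\delta$, depending on $y$ only through $(y_l)_{l\in G}$, whose union contains $y_j$ whenever*
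$$\Phi(G\cup\{j\})\ge\Big(1-\frac1{4n^2}\Big)\Phi(G).$$

*Proof.* Put $\psi(t)=\mathbb E\,\phi_G(W_jt)$. Then $\psi(0)=\Phi(G)$ and $\psi(y_j)=\Phi(G\cup\{j\})$. We must cover the set
$$E=\{t:\psi(t)\ge(1-1/(4n^2))\psi(0)\}.$$
By (3.1),
$$\psi(0)-\psi(t)=2\,\mathbb E\int\sin^2\Big(\frac{\tau W_jt}{2\delta}\Big)|\chi_G(\tau)|^2F(\tau)\,d\tau.$$
Thus $(\psi(0)-\psi(t))^{1/2}$ is subadditive. Every sum $t$ of $n$ elements of $E$ therefore has $\psi(t)\ge\frac34\Phi(G)$. Since $\mathbb P(W_j=0)\le1/2$, it follows that
$$\mathbb E\big[\phi_G(W_jt)\mathbf 1_{\{W_j\ne0\}}\big]\ge\Phi(G)/4.\tag{3.2}$$

Suppose that $t_1<\dots<t_f$ lie in $E$ and have gaps at least $\delta$. The numbers $e\,t_{l+1}+(n-e)t_l$, for $0\le e\le n$ and $l<f$, together with $nt_1$, form a set $X$ of $n(f-1)+1$ such sums. Its gaps are also at least $\delta$.

Translates of $\Delta$ with centers at least one apart sum to at most one. So $\sum_{t\in X}\phi_G(wt)\le1$ for each nonzero integer $w$. Summing (3.2) over $X$ gives $n(f-1)+1\le4/\Phi(G)$. Choose $f$ as large as possible, and take the intervals $[t_l-\delta,t_l+\delta]$. $\square$

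## 4. Decomposition of the Vertices

Fix an integer $1\le k\le d$, and put $\Lambda=2(dN)^k$. If $x_k^*>0$, let $\ell(x)$ be the integer power of two with $\ell(x)\le x_k^*<2\ell(x)$.

**Lemma 4.1** (Labels). *Each basis $B$ can be given a label $(z,\ell)\in\mathbb R^d\times(0,\infty)$ such that*
$$\ell=\ell(x_B),\qquad\|x_B-z\|_\infty\le\Lambda\ell.$$
*For a given $A$, at most $5(md)^k\log_2(dN)$ labels occur. All labels, for all possible $A$, belong to a deterministic set $\mathcal F$ with*
$$|\mathcal F|\le5(2N+1)^{k^2}(md)^k\log_2(dN).$$

*Proof.* Write $x=x_B$, and let $J$ index its $k-1$ largest coordinates in absolute value. Choose $I\subset B$ with $A_{IJ}$ invertible. Put $z_J=A_{IJ}^{-1}b_I$, and $z=0$ outside $J$. Then
$$x_J-z_J=-A_{IJ}^{-1}A_{IJ^c}x_{J^c},$$
so (2.1) gives $x_k^*\le\|x-z\|_\infty\le(dN)^kx_k^*$.

Choose $i\in B$ maximizing $|s_i(z)|$. Then $|s_i(z)|=\|A_B(x-z)\|_\infty$, and another application of (2.1) gives
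$$(dN)^{-k-1}|s_i(z)|\le x_k^*\le(dN)^d|s_i(z)|.$$
Given $I,J,i$ and the entries $A_{I\cup\{i\},J}$, the point $z$ is determined and $\ell$ has at most $5d\log_2(dN)$ possible values. Both counts follow. $\square$

**Definition 4.2** (Diffuse and structured points). Let $0<\varepsilon\le1$. A deterministic point $x$ with $x_k^*>0$ is *diffuse* if
$$\mathcal L\big(\langle a_i,x\rangle,\varepsilon\ell(x)\big)\le\frac1{2m}\qquad\text{for all }i\in[m].$$
Otherwise it is *structured*. A basis $B$ is diffuse or structured according to the point $x_B$.

## 5. Exclusion of Structured Vertices

Throughout this section, $d$ is large, $\Gamma:=\log(mN)\le2d^{1/20}$, and $k\le d^{1/10}$. Put
$$\nu=\lceil d^{1/10}\rceil,\qquad L=\lceil2\log_2m\rceil,\qquad\rho_r=4\nu^{-r-2},\qquad\delta_r=(6dN)^{-r-2}.$$
Let $H$ be the least integer with $\rho_H\le1/(4m)$. Then $1\le H\le C\log m/\log d$. We use Definition 4.2 with
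$$\varepsilon=\delta_{H+1}.$$

We begin with a single vector. Let $\pi_k$ be the supremum of $\mathbb P(y\text{ is a }\frac15\text{-vertex})$ over all $b$ and all $y$ with $y_k^*\ge1/2$.

**Lemma 5.1** (A single vector with $k$ large coordinates).

*(a) If $k=\lceil\log(3m/d)/\log(2/(3p))\rceil$, then $\pi_k\le\exp(-d/(6k))$.*

*(b) For each $K\ge2$ there is $k=k(K)$ such that $\pi_k\le4^{-Kd}$ whenever $m\le Kd$.*

*Proof.* If $|y_j|\ge1/2$, then $\mathcal L(A_{ij}y_j,1/5)\le p$, because $A_{ij}$ is an integer.

For (a), apply Lemma 3.3 to $k$ singletons with $\rho=p$ and $\theta=p/2$. Then $h=2k$ and $m(3p/2)^k\le d/3$, so
$$\pi_k\le\exp\Big(-\frac d{2k+1}+\frac d{6k}\Big)\le\exp\Big(-\frac d{6k}\Big).$$

For (b), put $h=8^{-K}$, $L'=\lceil\log_2(K/h)\rceil$ and $\rho=h/(4L')$. The Kolmogorov–Rogozin inequality [16] states that a sum of $n$ independent variables, each with $\mathcal L(\cdot,\delta)\le1/2$, has $\mathcal L(\cdot,\delta)\le C/\sqrt n$. So for $k$ large in terms of $K$, the large coordinates split into $L'$ sets whose sums have concentration at most $\rho$. Lemma 3.3 with $\theta=1/4$ gives $\pi_k\le h^de^d\le4^{-Kd}$. $\square$

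**Proposition 5.2** (No structured vertex). *The probability that some feasible basis is structured is at most*
$$\exp(2d^{2/3})\big(\pi_k+d^{-d/30}\big).$$

*Proof.* Since $|\mathcal F|\le\exp(d^{2/3})$, it suffices to treat one label $(z,\ell)\in\mathcal F$ and take a union bound. Dividing $b$ and $z$ by $\ell$, we may assume that $\ell=1$. Every vertex with this label is within $\varepsilon$, in the maximum norm, of a point of
$$\mathcal Y=\{y\in\varepsilon\mathbb Z^d:\|y-z\|_\infty\le\Lambda+1,\ y_k^*\ge1/2\}.$$
Call $y\in\mathcal Y$ *$r$-spread* if, for every row $i$, there are $2L$ disjoint sets $G$ with $\Phi(G)\le\rho_r$ at scale $\delta_r$. This is a deterministic property of $y$.

*Step 1: spread points give diffuse vertices.* Suppose that $y$ is $H$-spread, $\ell(x)=1$ and $\|x-y\|_\infty\le\varepsilon$. Lemma 3.5 gives
$$\mathcal L(\langle a_i,y\rangle,\delta_H/2)\le2\rho_H\le1/(2m).$$
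Since $|\langle a_i,x-y\rangle|\le dN\varepsilon=\delta_H/6$, the point $x$ is diffuse.

*Step 2: covering the remaining points.* For $0\le r\le H$, we claim that the points of $\mathcal Y$ that are not $r$-spread can be covered by
$$\exp(d^{2/3})\,\nu^{rd}\tag{5.1}$$
cubes of side $2\delta_r$.

Take such a point $y$ and a row $i$ for which the definition fails. We try to construct the $2L$ sets one after another. Each starts as $G=\varnothing$, with $\Phi(G)=1$. While $\Phi(G)>\rho_r$, add an index $j$, not used before, that satisfies
$$\Phi(G\cup\{j\})<\Big(1-\frac1{4\nu^4}\Big)\Phi(G).$$
Each set receives at most $\lceil4\nu^4\log(1/\rho_H)\rceil\le C\nu^4\Gamma$ indices.

At some point no such $j$ is available. At that time the set $U$ of used indices has size at most $CL\nu^4\Gamma\le Cd^{1/2}$, and the current set $G\subset U$ has $\Phi(G)>\rho_r$. Apply Lemma 3.6 with $n=\nu^2$. It places every $y_j$, $j\notin U$, in one of fewer than $1+4/(\nu^2\rho_r)=1+\nu^r$ intervals of length $2\delta_r$. So at most $\nu^r$ intervals are needed per coordinate.

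These intervals are determined by $i$, $U$, $G$ and $y_U$. Each coordinate of $y_U$ has at most $5\Lambda/\varepsilon$ possible values. The logarithm of the number of such data is therefore at most
$$Cd^{1/2}(k+H)\Gamma\le Cd^{0.65}\le d^{2/3}.$$
This proves (5.1).

*Step 3: the union bound.* Let $\mathcal Y_r$ be the set of $y\in\mathcal Y$ for which $r\ge0$ is the least index such that $y$ is not $r$-spread. From each cube in (5.1) that meets $\mathcal Y_r$, choose a representative $y'\in\mathcal Y_r$.

By Step 1, a structured feasible vertex $x$ with our label is within $\varepsilon\le\delta_r$ of $\mathcal Y_r$ for some $r\le H$. It is then within $3\delta_r$ of a representative $y'$. Since $3dN\delta_r=\delta_{r-1}/2$, this representative is a $(\delta_{r-1}/2)$-vertex.

For $r=0$, this event has probability at most $\pi_k$ for each representative.

For $r\ge1$, the representative is $(r-1)$-spread. Pair its $2L$ sets and apply Lemma 3.5. We can then use Lemma 3.3 with
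$$\rho=2\rho_{r-1}\le1/4,\qquad\theta=1/4,\qquad h=32L\nu^{-r-1}.$$
As $\rho_{r-1}>1/(4m)$, we have $h\ge1/m$ and hence $m2^{-L}/h\le1$. So each representative is a $(\delta_{r-1}/2)$-vertex with probability at most $eh^d$.

By (5.1), the total probability for our label is at most
$$\exp(d^{2/3})\Big(\pi_k+eH\,(32L/\nu)^d\Big).$$
Since $32L/\nu\le Cd^{-1/20}$, the second term in the parentheses is at most $d^{-d/30}$. $\square$

## 6. Path Length for Diffuse Vertices

In this section, $m\ge d\ge2$, $N$, $k\le d$ and $0<\varepsilon\le1$ are arbitrary.

**Proposition 6.1** (Diffuse part of the path). *The expected number of diffuse bases in $\Pi$ is at most $(mN)^{Ck}/\varepsilon$.*

*Proof.* Only the direction of $Z$ matters, so we may give it the density proportional to $e^{-\|z\|_2}$. Then $\mathbb E\|Z\|_1\le d^{3/2}$. Put
$$\mathcal C_B=\{v-tc:v\in\operatorname{cone}(a_i:i\in B),\ t\ge0\}.$$
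For $S\subset[m]$, let $\mathcal P(S)$ be the set of diffuse bases $B\subset S$ such that $Z\in\mathcal C_B$ and $s_i(x_B)\ge0$ for all $i\in S$. We must bound $\mathbb E|\mathcal P([m])|$.

Call a basis $B\subset S$ *isolated* if $s_i(x_B)>\varepsilon\ell(x_B)$ for all $i\in S\setminus B$.

*Step 1: counting isolated bases.* Fix $A$ and $S$. Put $\mu=1/(d^{3/2}N)$ and $v_B=\mu\sum_{i\in B}a_i$, so that $\|v_B\|_2\le1$. Translation by $v_B$ changes the density of $Z$ by a factor of at most $e$. Hence
$$\mathbb P(Z\in\mathcal C_B)\le e\,\mathbb P(Z\in\mathcal C_B+v_B).\tag{6.1}$$

Suppose that $B\ne B'$ are isolated and have the same label $(z,\ell)$, and that $Z$ lies in both $\mathcal C_B+v_B$ and $\mathcal C_{B'}+v_{B'}$. Then for some $t\ge0$,
$$Z+tc=\sum_{i\in B}\lambda_ia_i,\qquad\lambda_i\ge\mu,$$
and similarly for $B'$ with some $t'\ge0$. Assume that $t\le t'$. Some row of $B$ is not in $B'$, so
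$$\langle Z+tc,x_B-x_{B'}\rangle=\sum_{i\in B}\lambda_is_i(x_{B'})\ge\mu\varepsilon\ell.\tag{6.2}$$
In the same way, $\langle Z+t'c,x_{B'}-x_B\rangle\ge\mu\varepsilon\ell$. Adding the two inequalities shows that $\langle c,x_{B'}-x_B\rangle>0$. Now (6.2) yields
$$\langle Z,x_B-x_{B'}\rangle\ge\mu\varepsilon\ell.$$

Thus, for a given label, the numbers $\langle Z,x_B\rangle$ of such bases are $\mu\varepsilon\ell$ apart. By Lemma 4.1 they lie in an interval of length $2\Lambda\ell\|Z\|_1$. Sum over labels and use (6.1). The expected number of isolated bases with $Z\in\mathcal C_B$ is at most
$$F_0:=5e\,(md)^k\log_2(dN)\Big(1+\frac{2\Lambda d^{3/2}}{\mu\varepsilon}\Big)\le\frac{(mN)^{Ck}}{2\varepsilon}.$$

*Step 2: deleting one row.* If $B\in\mathcal P(S)$ is not isolated, then for some $i\in S\setminus B$ we have
$$B\in\mathcal P(S\setminus\{i\}),\qquad 0\le s_i(x_B)\le\varepsilon\ell(x_B).$$
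For fixed $B$ and $i$, the first event and the point $x_B$ are independent of $a_i$. On that event $x_B$ is diffuse, so the second event has conditional probability at most $1/(2m)$. Summing over $B$ and $i$ gives
$$\mathbb E|\mathcal P(S)|\le F_0+\frac1{2m}\sum_{i\in S}\mathbb E|\mathcal P(S\setminus\{i\})|.$$
The finite number $F=\max_S\mathbb E|\mathcal P(S)|$ therefore satisfies $F\le F_0+F/2$. Hence $F\le2F_0$. $\square$

## 7. The Whole Linear Program

*Proof of Theorem 1.2.* We first bound $|\Pi|$ under slightly weaker hypotheses: $\log(mN)\le2d^{1/20}$ in (a) and (b), and $p\le1/(2m)$ in (c).

For (a), choose $k$ as in Lemma 5.1(a). Since $\log(2/(3p))\ge0.4\log(1/p)$, we have $k+H\le C\kappa$ and $k\le Cd^{1/20}$. By Proposition 5.2, every feasible basis is diffuse on an event $\mathcal E$ with
$$\mathbb P(\mathcal E^c)\le\exp(-d^{0.92}).$$
By Proposition 6.1,
$$\mathbb E\big[|\Pi|\mathbf 1_{\mathcal E}\big]\le(mN)^{C\kappa}.$$
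Markov's inequality gives the claim.

For (b), assume that $K\ge2$ and choose $k$ as in Lemma 5.1(b). If $d$ is large in terms of $K$, Proposition 5.2 gives $\mathbb P(\mathcal E^c)\le2^{-m}$. Since $|\Pi|\le2^m$ always, we obtain $\mathbb E|\Pi|\le(dN)^{C(K)}$. The remaining values of $d$ are absorbed into $C(K)$.

For (c), take $k=1$ and $\varepsilon=1/3$. The largest coordinate of $x$ alone gives $\mathcal L(\langle a_i,x\rangle,\ell(x)/3)\le p$. So every basis is diffuse, and Proposition 6.1 applies directly.

*The algorithm.* We add the constraints one at a time, as in [1]. To start, generate the artificial rows
$$g_j=2d^2Ne_j+\zeta_j\quad(1\le j\le d),\qquad g_0=-2d^2N(1,\dots,1)+\zeta_0,$$
where the entries of the $\zeta_j$ are independent and uniform on $\{-N,\dots,N\}$. Necessarily $p\ge1/(2N+1)$, so the enlarged matrix is a $(3d^2N,p)$-matrix.

Every $v\ne0$ satisfies
$$\max\Big(\max_jv_j,\ -\sum_jv_j\Big)\ge\|v\|_\infty/d,$$
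and hence $\max_j\langle g_j,v\rangle>0$. Therefore
$$P_0=\{x:\langle g_j,x\rangle\le\beta,\ 0\le j\le d\},\qquad\beta=1+3d^3N(dN)^d\|b\|_\infty,$$
is a bounded simplex. Each nonempty face of $\{Ax\le b\}$ contains a point of the interior of $P_0$. To see this, take a minimal face inside it, solve a maximal nonsingular subsystem with the other coordinates set to zero, and use (2.1).

Let $P_j$ be $P_0$ together with the first $j$ original constraints. Apply the lexicographic rule to the enlarged system. The algorithm has three stages.

1. Sample $Z$, and find the best of the $d+1$ vertices of $P_0$ for the objective $Z$.
2. For $j=0,\dots,m-1$, start from the $Z$-optimal vertex of $P_j$. If it satisfies constraint $j+1$, keep it. Otherwise follow the shadow path of $P_j$ for the objectives $Z-ta_{j+1}$ until an edge crosses the hyperplane of that constraint, and move to the crossing point. If no edge crosses it, report infeasibility.
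3. Follow the shadow path of $P_m$ for $Z+tc$ to its last basis. If an artificial row has a positive multiplier for $c$, report unboundedness. Otherwise return the vertex.

In stage 2, the crossing edge is optimal for $Z-ta_{j+1}$ for some $t\ge0$. So $Z$ is a nonnegative combination of $a_{j+1}$ and the rows defining that edge. The crossing point is thus $Z$-optimal in $P_{j+1}$. If no edge crosses, the last vertex minimizes $\langle a_{j+1},x\rangle$ on $P_j$, so $P_{j+1}$ is empty. By the choice of $\beta$, the program is then infeasible.

In stage 3, if all artificial multipliers vanish, the remaining multipliers certify optimality for (1.1). Otherwise every optimum in $P_m$ lies on the boundary of $P_0$. By the choice of $\beta$, the feasible program (1.1) then has no optimum, so it is unbounded.

The algorithm follows at most $m+1$ shadow paths. Each belongs to a $(3d^2N,p)$-matrix with between $d+1$ and $3m$ rows. Each has a target objective, $-a_{j+1}$ or $c$, that is independent of this matrix and of $Z$. These matrices satisfy the weaker hypotheses used above, with $\kappa$ replaced by at most $C\kappa$ and $K$ by $K+2$. Sum the expectations over the paths. In (a), also use
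$$(m+1)\exp(-d^{0.92})\le\exp(-d^{0.9}).$$
This completes the proof. $\square$

## 8. Lower Bound

Long shadows arise from the deformed products of Amenta and Ziegler [2]. Black [5] showed that they can also defeat a random starting objective. We need a version with small integer coefficients, and obtain it from a sawtooth description of the parabola similar to the one in [24].

**Lemma 8.1** (A long path with small coefficients). *Let $w\ge2$ and $n\ge1$ be integers, and put $D=3n+2$. There are a vector $c'\in\{0,\pm1\}^D$ and a polytope $Q\subset[0,\infty)^D$ with the following properties.*

*The polytope is defined by at most $n(w+7)+5$ inequalities whose coefficients and right-hand sides are integers bounded by $w^3$ in absolute value.*

*For standard Gaussian $Z'$, with probability at least $1-16(n+1)w^{-n}$, there are at least $w^n/2$ values of $t\ge0$ for which the sets of maximizers of $Z'+tc'$ on $Q$ are pairwise disjoint.*

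*Proof.* Take variables $U_r,V_r\in[0,1]$ for $0\le r\le n$, with $V_0\ge U_0$. For $1\le r\le n$ and integers $0\le i\le w$, impose
$$w^2V_r-2iwU_r+i^2\ge\begin{cases}V_{r-1},&i\text{ even},\\V_{r-1}-2U_{r-1}+1,&i\text{ odd}.\end{cases}\tag{8.1}$$
Add variables $Y_1,\dots,Y_n$ with $Y_1=w^3U_n$ and $Y_{s+1}=w^3Y_s$. This defines $Q$.

We claim that $V_r\ge U_r^2$ on $Q$. This is clear for $r=0$. The left side of (8.1) equals
$$w^2(V_r-U_r^2)+(wU_r-i)^2.$$
By induction, the right side is at least $U_{r-1}^2$ for even $i$ and at least $(1-U_{r-1})^2$ for odd $i$. The number $wU_r$ is at some distance $a\in[0,1]$ from an admissible even integer and at distance $1-a$ from an admissible odd one. Use the even inequality if $a\le U_{r-1}$, and the odd one otherwise. This proves the claim.

Conversely, for each $u\in w^{-n}\mathbb Z\cap[0,1]$ there is a point of $Q$ with $(U_n,V_n)=(u,u^2)$. Indeed, put
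$$U_n=u,\qquad U_{r-1}=\operatorname{dist}(wU_r,2\mathbb Z),\qquad V_r=U_r^2.$$
Then (8.1) holds, and $U_0\in\{0,1\}$ gives $V_0=U_0$.

Let $c'$ be the objective $U_n-V_n$. On $Q$,
$$\langle Z'+tc',x\rangle=\alpha U_n+t(U_n-V_n)+E(x),$$
where
$$\alpha=\sum_{s=1}^nw^{3s}Z'_{Y_s},\qquad|E(x)|\le W:=\sum_{r=0}^n\big(|Z'_{U_r}|+|Z'_{V_r}|\big).$$
The Gaussian variable $\alpha$ is independent of $W$ and has standard deviation at least $w^{3n}$. So $|\alpha|>8Ww^{2n}$ with probability at least $1-16(n+1)w^{-n}$.

On this event, take any grid point $u$ for which $2u-1$ has the sign of $\alpha$. There are at least $w^n/2$ such points. Put $t=\alpha/(2u-1)\ge|\alpha|$. Then
$$\alpha U_n+t(U_n-V_n)=t(2uU_n-V_n)\le tu^2-t(U_n-u)^2,$$
and the value $tu^2$ is attained on $Q$. Every maximizer of $Z'+tc'$ therefore satisfies
$$(U_n-u)^2\le2W/t<w^{-2n}/4.$$
These sets are disjoint for different $u$. $\square$

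**Remark 8.2.** Taking $w=2$ gives an instance without noise, with $m\le3d$ and $N=8$, whose path has length $2^{\Omega(d)}$ with high probability.

*Proof of Theorem 1.3.* Put
$$w=\lfloor d^{1/3}\rfloor,\qquad n=\Big\lfloor\frac{\log(m/(101d))}{3\log q}\Big\rfloor-1,\qquad D=3n+2.$$
The hypotheses give
$$1\le n\le d^{1/2},\qquad n\ge\frac{\log(m/d)}{C\log q},\qquad m\ge101dq^{D+1}.$$
Let $Q$ and $c'$ be as in Lemma 8.1. Write $x=(x',x'')\in\mathbb R^D\times\mathbb R^{d'}$, where $d'=d-D\ge d/2$, and put $c=(c',0)$.

To *encode* an inequality $\langle g,x'\rangle\le\gamma$, use the row $(g-(q-1)(1,\dots,1),\,0)$ of $M$ and the entry $\gamma+q-1$ of $\bar b$. After the noise is added, the constraint reads
$$\langle g-f,x'\rangle+\langle r,x''\rangle\le\gamma+f_0.\tag{8.2}$$
Here $f\ge0$ coordinatewise, $f_0\ge0$, and $r$ is the noise in the last $d'$ columns. Call the row *exact* if $f=0$ and $f_0=0$. This has probability $q^{-D-1}$ and is independent of $r$.

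Encode each inequality of $Q$ in $\lceil2q^{D+1}\log d\rceil$ rows. For large $d$ this uses at most $dq^{D+1}$ rows. With probability at least $1-1/d$, every inequality has an exact copy.

In all remaining rows, encode the trivial inequality $0\le0$. There are at least $100dq^{D+1}$ of them. By Chernoff's inequality, at least $40d'$ are exact with probability at least $1-e^{-d}$. The first $40d'$ exact rows impose
$$\langle r_l,x''\rangle\le0,\qquad1\le l\le40d',\tag{8.3}$$
with independent noise vectors $r_l$.

We show that (8.3) forces $x''=0$ with high probability. For each set $S$ of fewer than $d'$ indices, choose a unit vector $u_S$ that depends only on $(r_l)_{l\in S}$ and is orthogonal to these vectors. If (8.3) has a nonzero solution, then some $\pm u_S$ is a solution. Indeed, take $S$ to index a basis of the span of the $r_l$ if this span is proper, and otherwise use an extreme ray of the cone (8.3).

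For fixed $u\ne0$, we have $\mathbb P(\langle r_l,u\rangle=0)\le1/2$. By symmetry, $\mathbb P(\langle r_l,u\rangle>0)\ge1/4$. So the probability of a nonzero solution is at most
$$2\sum_{j<d'}\binom{40d'}j(3/4)^{39d'}\le2(40e)^{d'}(3/4)^{39d'}\le e^{-d'}.$$

On all these events, the exact rows force $x''=0$ and $x'\in Q$. Conversely, every point of $Q\times\{0\}$ satisfies every constraint (8.2), because $Q\subset[0,\infty)^D$. The feasible region is therefore exactly $Q\times\{0\}$.

For each $t\ge0$, the path contains a basis whose vertex maximizes $Z+tc$ on this region. By Lemma 8.1, with probability at least $1-Cd^{-1/3}$ it visits at least
$$w^n/2\ge d^{n/4}\ge d^{\,\log(m/d)/(C\log q)}$$
distinct vertices. $\square$

This argument counts distinct vertices, so it does not depend on how ties are broken. It also applies to stage 3 of the algorithm, since $Q\times\{0\}$ lies inside $P_0$. By averaging over $\xi$, the same lower bound holds for some deterministic right-hand side.
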